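\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimM}{\overline{\dim}_{\mathcal M_\infty}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{The flexible side of the fractal Onsager conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

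\begin{document}

\begin{abstract}
The $\beta$-model of Frisch, Sulem and Nelkin predicts that a turbulent velocity field with H\"older exponent $\theta$ dissipates energy on a set of dimension $2+3\theta$. De Rosa and Haffter proved that weak solutions of the incompressible Euler equations conserve energy if their singular set is smaller than this and their gradient blows up at a controlled rate. They asked whether the threshold is sharp. We prove that it is. For every $\theta\in(0,1/3)$ and $\gamma>2+3\theta$ we construct $\theta$-H\"older weak solutions on $\T^3$, with any prescribed positive $C^1$ energy profile, which are \emph{locally constant} outside a closed set whose time slices have Minkowski dimension at most $\gamma$, uniformly in time. These solutions have the regularity predicted by the $\beta$-model in every $L^p$, up to an arbitrarily small loss. We also extend the Besov version of the conservation theorem to larger blow-up rates.
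\end{abstract}

\maketitle

\noindent\textbf{MSC (2020):} 35Q31 - 35D30 - 76F05 - 28A80.

\section{Introduction}

This paper concerns the incompressible Euler equations
\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_t v+\dv(v\otimes v)+\nabla p=0\\
\dv v=0
\end{array}\right.
\end{equation}
on $\T^3\times[0,T]$, where $\T^3=\R^3/\Z^3$. A weak solution is a divergence-free field $v\in L^2$ such that
\begin{equation}\label{weak}
\iint\big(v\cdot\partial_t\varphi+v\otimes v:\nabla_x\varphi\big)\,dx\,dt=0
\end{equation}
for every smooth divergence-free $\varphi$ with compact support in time. Its kinetic energy is $e_v(t)=\frac12\int|v(x,t)|^2\,dx$.

Onsager \cite{Ons} predicted that the H\"older exponent $1/3$ is the threshold for the conservation of $e_v$. Conservation above it was proved by Constantin, E and Titi \cite{CET}, after Eyink \cite{Ey}. Below it, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS09,DS13} led to the non-conservative solutions of Isett \cite{Is} and to the dissipative ones of Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}.

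The exponent $1/3$ belongs to Kolmogorov's theory, where dissipation fills the space. To account for intermittency, the $\beta$-model \cite{FSN} assumes instead that dissipation takes place on a set of dimension $\gamma<3$. It predicts that velocity increments near this set have H\"older exponent $\theta$, and that the $p$-th order structure function has exponent $\zeta_p$, where
\begin{equation}\label{beta}
\gamma=2+3\theta,\qquad \zeta_p=p\theta+3-\gamma .
\end{equation}

De Rosa and Haffter \cite{DH} proved the rigid side of this prediction. Write $(S)_\eps$ for the closed $\eps$-neighbourhood of $S$, and $|S|$ for its volume. For a family of closed sets $S_t\subset\T^3$, let $\dimM(\{S_t\})$ be the infimum of all $s\ge0$ for which $|(S_t)_\eps|\le C_s\eps^{3-s}$ for all $\eps>0$ and almost every $t$. Suppose that, for almost every $t$,
\begin{equation}\label{grad}
v(t)\in C^1(\T^3\setminus S_t),\qquad |\nabla v(x,t)|\le C(t)\dist(x,S_t)^{-\kappa},\qquad C\in L^3((0,T)),
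\end{equation}
with the convention $\dist(x,\emptyset)=1$. They showed that a weak solution in $L^3_tC^\theta_x\cap C^0_tL^2_x$ conserves energy if $\kappa\le1-\theta$ and $\dimM(\{S_t\})<2+3\theta$. They asked whether convex integration can show that this dimension is optimal.

The rigid side has since been developed further. De Rosa and Isett \cite{DI} obtained the exponents of the $\beta$-model without \eqref{grad}, using a Lagrangian notion of dimension for the support of the dissipation. De Rosa, Drivas, Inversi and Isett \cite{DDII} gave lower bounds for the space-time Hausdorff dimension of the dissipation measure. On the flexible side, the closest result is that of Novack and Vicol \cite{NV}, which builds on \cite{BMNV} and was extended to the local energy inequality by Giri, Kwon and Novack \cite{GKN}. It provides non-conservative solutions in $C^0_t(H^s\cap L^{1/(1-2s)})$ for all $s<1/2$. This regularity corresponds to the end point $\gamma=2$ of \eqref{beta}, but concentration on a small set is supported there only by heuristics \cite[Remark 1.2]{NV}. H\"older solutions that are smooth outside a small set of \emph{times} were built in \cite{DH21}, and H\"older solutions that are smooth outside a prescribed open set in \cite{IO,EPP}. To our knowledge, no non-conservative H\"older solution was known to have a singular set of dimension less than $3$ at every time.

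Our main result answers the question of De Rosa and Haffter for every $\theta\in(0,1/3)$.

\begin{theorem}\label{t:main}
Let $\theta\in(0,1/3)$ and $\gamma\in(2+3\theta,3)$, and let $e\in C^1([0,T])$ be strictly positive. There exist a weak solution $v\in C^\theta(\T^3\times[0,T])$ of \eqref{E} and a closed set $S\subset\T^3\times[0,T]$ such that
\begin{enumerate}[label=(\roman*)]
\item $e_v(t)=e(t)$ for every $t\in[0,T]$;
\item $v$ is locally constant, in space and time, outside $S$;
\item the slices $S_t=\{x:(x,t)\in S\}$ satisfy $|(S_t)_\eps|\le C\eps^{3-\gamma}$ for all $t\in[0,T]$ and $\eps>0$.
\end{enumerate}
In particular, $v\in L^\infty\big((0,T);B^{\theta+(3-\gamma)/p}_{p,\infty}(\T^3)\big)$ for every $p\in[1,\infty]$.
\end{theorem}

By (ii), condition \eqref{grad} holds with $C\equiv0$. Hence $2+3\theta$ is the exact threshold for every blow-up rate $\kappa\in[0,1-\theta]$. The Besov exponent is $\zeta_p/p$, with $\zeta_p$ as in \eqref{beta}. For $p=2$ we obtain dissipative solutions in $C^\theta\cap C^0_tH^s$ whenever $s<(1-\theta)/2$. As $\theta\downarrow0$ this gives the regularity of \cite{NV} with H\"older continuous solutions, and as $\theta\uparrow1/3$ it gives that of \cite{Is,BDSV}.

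The main theorem of \cite{DH} is stated for Besov spaces. In that setting we improve the conservation criterion and prove its sharpness.

\begin{theorem}\label{t:besov}
Let $\theta\in(0,1/3)$, $r\in(1,\infty]$, $\kappa\ge0$, and define $h\le\theta$ by
\[
1-3h=\frac{r}{r-1}(1-3\theta).
\]
Consider weak solutions $v\in L^3((0,T);B^\theta_{3r,\infty}(\T^3))\cap C^0([0,T];L^2(\T^3))$ of \eqref{E} that satisfy \eqref{grad}.
\begin{enumerate}[label=(\roman*)]
\item The energy of $v$ is constant if
\begin{equation}\label{threshold}
\dimM(\{S_t\})<\begin{cases}2+3h&\text{for }\kappa\le1-h,\\ 3-\frac{\kappa}{1-h}(1-3h)&\text{for }\kappa>1-h.\end{cases}
\end{equation}
\item If $h\ge0$, that is $3r\theta\ge1$, then for every $\gamma>2+3h$ there is such a solution with strictly decreasing energy and $\dimM(\{S_t\})\le\gamma$.
\end{enumerate}
\end{theorem}

In \cite[Theorem 1.1]{DH} the number $1-h$ in \eqref{threshold} is replaced by $1-\theta$. Part (i) is therefore stronger when $r<\infty$ and $\kappa>1-\theta$. Part (ii) shows that the first line of \eqref{threshold} is optimal for all $h\ge0$. We do not settle the optimality of the second line, the case $h<0$, or the case of equality. We also make no claim about the local energy inequality.

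The construction alternates two operations on subsolutions, both local in space and time. The first lowers the amplitude of the error with the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS}. Following Isett \cite{Is}, we first split the error into pieces with disjoint supports. The gluing of \cite{Is} and the Newton iteration of Giri and Radu \cite{GR} do this by solving nonlocal equations. We use instead a truncated Cauchy--Kovalevskaya expansion across tilted hyperplanes. The second operation shrinks the support of the error. It replaces the subsolution by a piecewise constant one and then adds the plane waves of \cite{DS09} with a piecewise constant profile. Piecewise affine convex integration with control of the interfaces was developed for elasticity by R\"uland, Zillinger and Zwicknagl \cite{RZZ}. The only result we take from the convex integration literature is Lemma \ref{l:mikado}.

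\section{Preliminaries}

\subsection*{Besov spaces}
For $s\in(0,1)$, a function $f\in L^p$ belongs to $B^s_{p,\infty}$ if $[f]_{B^s_{p,\infty}}=\sup_{y\ne0}|y|^{-s}\|f(\cdot+y)-f\|_{L^p}$ is finite. If $f$ is locally constant outside a closed set $S$, then $f(x+y)=f(x)$ whenever $\dist(x,S)>|y|$. For such $f$,
\begin{equation}\label{embed}
f\in C^\theta\ \text{ and }\ |(S)_\eps|\le C\eps^{3-\gamma}\quad\Longrightarrow\quad f\in B^{\theta+(3-\gamma)/p}_{p,\infty}.
\end{equation}
Let $v$ be a weak solution, periodic or compactly supported, and let $v_\delta$ be its spatial mollification. By \cite{CET},
\[
|e_v-e_{v_\delta}|\le C\delta^{2s}[v(t)]^2_{B^s_{3,\infty}},\qquad |e_{v_\delta}'|\le C\delta^{3s-1}[v(t)]^3_{B^s_{3,\infty}}.
\]
So $e_v$ is constant if $v\in L^3_tB^s_{3,\infty}\cap C^0_tL^2$ with $s>1/3$. If $v\in L^\infty_tB^s_{3,\infty}\cap C^0_tL^2$ with $s<1/3$, the choice $\delta=|t-t'|^{1/(1-s)}$ gives the known regularity
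\begin{equation}\label{energyreg}
e_v\in C^{2s/(1-s)}.
\end{equation}

\subsection*{Constants}
The construction takes place in $\R^4$, with points $z=(x,t)$. From now on $\nabla$ is the space-time gradient and $B_r\subset\R^4$ is the closed ball of radius $r$ around the origin. It depends on two integers $n\ge10$ and $M$, and we set
\[
\alpha=1/n,\qquad N=M^n,\qquad \eta=N^{-\alpha}=1/M,\qquad J=8\cdot25^4,\qquad K=10J^2n .
\]
We always assume that $M$ is large in terms of $n$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $n$, but not on $M$ or on the subsolution. We write $X\lessapprox Y$ if $X\le C_\sigma N^\sigma Y$ for every $\sigma>0$, with $C_\sigma$ independent of the same quantities. We fix a smooth kernel $\varrho$ supported in $B_1$, with integral $1$ and vanishing moments of orders $1,\dots,n-1$, and put $\varrho_s=s^{-4}\varrho(\cdot/s)$.

\subsection*{Potentials}
The index $4$ stands for time, and repeated indices are summed. Let $\W$ be the space of $4$-tensors on $\R^4$ with
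\[
\Phi^{abcd}=-\Phi^{bacd}=\Phi^{cdab},\qquad \Phi^{4b4d}=0 .
\]
A \emph{potential} is a $\W$-valued function. As in \cite{DS09}, it generates a symmetric, divergence-free matrix field
\[
U[\Phi]^{ac}=\partial_b\partial_d\Phi^{abcd},\qquad U[\Phi]=\begin{pmatrix}F&v\\ v^{T}&0\end{pmatrix}.
\]
We call $v=v[\Phi]$ its \emph{velocity}, write $F=F[\Phi]$, and call $R=R[\Phi]=(F-v\otimes v)^\circ$ its \emph{stress}. Here $^\circ$ denotes the trace-free part. With $p=\frac13\operatorname{tr}(F-v\otimes v)$ we have
\begin{equation}\label{ER}
\partial_tv+\dv(v\otimes v+R)+\nabla_xp=0,\qquad\dv v=0 .
\end{equation}

For $\xi=(\xi_x,\xi_t)$ with $\xi_x\neq0$, let $V_\xi$ be the space of symmetric $4\times4$ matrices with $U^{44}=0$ and $U\xi=0$. Put $\nu=(\xi_x,0)/|\xi_x|^2$ and
\[
(\mathcal P_\xi U)^{abcd}=U^{ac}\nu^b\nu^d-U^{bc}\nu^a\nu^d-U^{ad}\nu^b\nu^c+U^{bd}\nu^a\nu^c .
\]
Then
\begin{equation}\label{symbol}
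\mathcal P_\xi U\in\W\qquad\text{and}\qquad\xi_b\xi_d(\mathcal P_\xi U)^{abcd}=U^{ac}\qquad\text{for }U\in V_\xi .
\end{equation}
For example, if $u\in\R^3$, then $(u,1)^{\otimes2}-(0,1)^{\otimes2}\in V_\xi$ for $\xi_x\perp u$ and $\xi_t=0$. This matrix is thus generated by a quadratic potential, which has velocity $u$ and stress $0$.

\subsection*{Galilean frames}
Let $\ell,\tau>0$ and $c=\ell/\tau$. Given $\Phi$ with velocity $v$ and stress $R$, its \emph{frame} at $z=(x_0,t_0)$ is the map
\[
\A_z(x,t)=(x_0+\ell x+\tau t\,v(z),\ t_0+\tau t).
\]
Let $L$ be its linear part. We transform any potential $\Psi$ into $\tau^2(L^{-1})^{\otimes4}\,\Psi\circ\A_z$. This preserves $\W$ and turns $U[\Psi]$ into $\tau^2L^{-1}(U[\Psi]\circ\A_z)L^{-T}$. Since $\tau L^{-1}(v,1)=((v-v(z))/c,1)$, the transform of $\Phi$ plus the quadratic potential with velocity $-v(z)/c$ from the example is a potential $\tilde\Phi$ with velocity and stress
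\[
\tilde v=\frac{v\circ\A_z-v(z)}{c},\qquad\tilde R=\frac{R\circ\A_z}{c^2}.
\]
When we work \emph{in a frame} we use these rescaled quantities, and usually drop the tildes.

\begin{definition}
A potential $\Phi\in C_c^\infty(\R^4;\W)$ is \emph{$(\ell,\tau)$-regular} if, in its frame at every $z\in\R^4$,
\[
|\tilde v|\le\eta,\qquad|\tilde R|\le\eta,\qquad|\nabla^K\tilde\Phi|\le\eta\qquad\text{on }B_{10}.
\]
Its \emph{active set} and its \emph{envelope} are the compact sets
\[
A=\supp R\cup\supp\nabla v,\qquad\Omega=\bigcup_{z\in A}\A_z(B_{10}).
\]
\end{definition}

\begin{lemma}\label{l:frames}
Let $\Phi$ be $(\ell,\tau)$-regular.
\begin{enumerate}[label=(\alph*)]
\item If $\A_z(B_{10})$ meets $\A_{z'}(B_{10})$, then $\A_z^{-1}\A_{z'}$ is, up to a translation, a shear $(x,t)\mapsto(x+tu,t)$ with $|u|\le2\eta$.
\item There are finitely many $z_i\in A$ such that the sets $\A_{z_i}(B_3)$ cover $A$, and the sets $\A_{z_i}(B_{10})$ can be divided into $25^4$ classes, each consisting of pairwise disjoint sets.
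\item In every frame there is $G\in C^\infty(B_{10};\W)$ with $\|G\|_{C^K}\lesssim\eta$, $v[G]=\tilde v$ and $R[G]=\tilde R$. For every $\Psi$, the potentials $G+\Psi$ and $\tilde\Phi+\Psi$ have the same velocity and stress on $B_{10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), compare $v(z)$ and $v(z')$ with the value of $v$ at a common point.

For (b), take a maximal family of points $z_i\in A$ with disjoint sets $\A_{z_i}(B_1)$. By (a), the sets $\A_{z_i}(B_3)$ cover $A$. Moreover $\A_{z_j}(B_1)\subset\A_{z_i}(B_{25})$ whenever $\A_{z_j}(B_{10})$ meets $\A_{z_i}(B_{10})$. Comparing volumes, there are at most $25^4$ such $j$, including $i$. The classes can then be chosen greedily.

For (c), let $Q$ be the Taylor polynomial of $\tilde\Phi$ of degree $K-1$, so that $\|\tilde\Phi-Q\|_{C^K}\lesssim\eta$. The linear map $Q\mapsto(v[Q],F[Q]^\circ)$ acts on a finite-dimensional space, and the image of our $Q$ is $O(\eta)$ on $B_{10}$. So there is a polynomial $Q'=O(\eta)$ with the same image. Take $G=\tilde\Phi-Q+Q'$.
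\end{proof}

By (a), an estimate on a potential supported in $\A_{z_i}(B_{10})$ passes from the frame at $z_i$ to $B_{10}$ in any other frame, with a bounded factor. We use this without further comment.

\subsection*{Tilted grids}
Fix an orthonormal basis $\xi_1,\dots,\xi_4$ of $\R^4$ whose vectors all have time component $1/2$. Let $\mathbb L$ be the lattice they generate. A \emph{grid cube of side $s$} is a closed cell of $s\mathbb L$. For $Z\subset\R^4$, let $\cN(Z,s)$ be the maximum over $t$ of the number of grid cubes of side $s$ that meet both $Z$ and the slab $\R^3\times[t-s,t+s]$.

Passing to the $Cs$-neighbourhood of $Z$ increases $\cN(Z,s)$ by a bounded factor. The time slices of this neighbourhood have volume $\lesssim s^3\cN(Z,s)$. If $Z$ has diameter at most $D$, with $D\ge s$, and lies in a hyperplane with normal $\xi$, where $|\xi_x|=1$, then
\begin{equation}\label{plane}
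\cN(Z,s)\lesssim(1+|\xi_t|)(D/s)^2 .
\end{equation}
Let $P=\{z:|\xi_k\cdot z|\le4\text{ for }k=1,\dots,4\}$, so that $B_4\subset P\subset B_8$. With the points of Lemma \ref{l:frames}(b), define
\begin{equation}\label{cells}
P_i=\A_{z_i}(P),\qquad O_i=\operatorname{int}P_i\setminus\bigcup_{j<i}P_j .
\end{equation}
The sets $O_i$ are open and disjoint. They cover $\bigcup_iP_i\setminus\bigcup_i\partial P_i$, and $\partial O_i\subset\bigcup_j\partial P_j$.

\subsection*{Mikado flows}
We denote by $\langle\cdot\rangle$ the mean over a periodic variable.

\begin{lemma}[{\cite[Lemma 2.3]{DaS}}]\label{l:mikado}
There is a smooth map $W=W(R,y)\in\R^3$, defined for $y\in\T^3$ and symmetric matrices $R$ in a neighbourhood of $\Id$, such that
\[
\dv_yW=0,\qquad\dv_y(W\otimes W)=0,\qquad\langle W\rangle=0,\qquad\langle W\otimes W\rangle=R .
\]
\end{lemma}

\subsection*{Box splines}
Let $\xi_5=\sum_{k\le4}\xi_k$ and $\xi_6=\sum_{k\le4}k\xi_k$. Any four of $\xi_1,\dots,\xi_6$ are linearly independent. Let $b$ be the density of $\sum_{k\le6}u_k\xi_k$, where the $u_k$ are independent and uniform in $[-\frac12,\frac12]$. Put $\mathcal Q_sf(z)=\sum_{q\in s\mathbb L}f(q)\,b((z-q)/s)$. The next facts are classical \cite{BHR}, and we include the short proof.

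\begin{lemma}\label{l:spline}
The function $b$ is $C^{1,1}$ and has compact convex support. It is locally a polynomial of degree at most $2$ outside finitely many hyperplanes, none of the form $\{t=\mathrm{const}\}$. Moreover,
\[
\|\nabla^j(f-\mathcal Q_sf)\|_\infty\le Cs^{2-j}\|\nabla^2f\|_\infty,\qquad j=0,1,2 .
\]
\end{lemma}

\begin{proof}
For $j\ne k$, the derivative $\partial_{\xi_j}\partial_{\xi_k}b$ is a linear combination of indicator functions of parallelepipeds spanned by the other four vectors. These derivatives span all second derivatives, since each $\xi_j$ is a combination of the other vectors. Every face of the parallelepipeds is parallel to some $\xi_k$, which has positive time component. This proves the first two claims.

The Fourier transform of $b$ is $\prod_k\sin(\zeta\cdot\xi_k/2)/(\zeta\cdot\xi_k/2)$. It is even and equals $1$ at the origin. At each $\zeta\in2\pi\mathbb L\setminus\{0\}$ at least three factors vanish. By Poisson summation, $\mathcal Q_s$ reproduces affine functions. The estimate follows by subtracting from $f$ its first order Taylor polynomial.
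\end{proof}

\section{Some remarks and proofs of the theorems}

\subsection*{Dimension $d\ge3$}
Adding variables on which the solution does not depend, we obtain Theorem \ref{t:main} on $\T^d$, with threshold $d-1+3\theta$. Our argument does not cover $d=2$, where Lemma \ref{l:mikado} is not available.

\subsection*{Heuristics}
This paragraph is only meant to explain the exponents. Consider an error of amplitude $c^2$ that varies at length $\ell$ and time $\ell/c$, and occupies a volume $\phi$. The corresponding energy flux is $c^3\phi/\ell$. We have two operations which preserve it:
\[
(\ell,c,\phi)\mapsto(N^{-3/2}\ell,\ N^{-1/2}c,\ \phi),\qquad(\ell,c,\phi)\mapsto(N^{-1}\ell,\ c,\ N^{-1}\phi).
\]
The first is the scaling of Kolmogorov, and the second is that of a shock. If we mix them so that $c\simeq\ell^\theta$, then $\phi\simeq\ell^{1-3\theta}$. This is the volume of the $\ell$-neighbourhood of a set of dimension $2+3\theta$.

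\subsection*{The two steps}
The next propositions, proved in Sections \ref{s:A} and \ref{s:B}, carry out these operations with a loss $N^{O(\alpha)}$. Primes refer to the new potential, and $\Omega_t$ is the slice of $\Omega$ at time $t$.

\begin{proposition}\label{p:A}
Let $\Phi$ be $(\ell,\tau)$-regular, and let $\ell'=N^{-3/2}\ell$ and $\tau'=N^{-1-2\alpha}\tau$. There is an $(\ell',\tau')$-regular potential $\Phi'$ such that
\begin{equation}\label{common}
\Phi'=\Phi\text{ outside }\Omega,\qquad\|v'-v\|_\infty\le Nc,\qquad(\Omega'_t)_{\ell/2}\subset\Omega_t\ \text{ for all }t .
\end{equation}
\end{proposition}

\begin{proposition}\label{p:B}
Let $\Phi$ be $(\ell,\tau)$-regular, and let $\ell'=N^{-1-\alpha}\ell$ and $\tau'=N^{-1-3\alpha}\tau$. There is an $(\ell',\tau')$-regular potential $\Phi'$ which satisfies \eqref{common} and
\[
|\Omega'_t|\le N^{-1+3\alpha}|\Omega_t|\qquad\text{for all }t .
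\]
\end{proposition}

In the first case $c'=N^{-1/2+2\alpha}c$, and in the second $c'=N^{2\alpha}c$. In the rest of this section, constants may depend on all fixed parameters, including $N$.

\begin{proposition}\label{p:block}
Let $\theta\in(0,1/3)$ and $\gamma\in(2+3\theta,3)$. There is a nonzero, compactly supported, divergence-free $V\in C^\theta(\R^4;\R^3)$ which satisfies \eqref{weak} for every smooth divergence-free $\varphi$. It is locally constant outside a compact set $\Sigma$ with $|(\Sigma_t)_\eps|\lesssim\eps^{3-\gamma}$ for all $t$ and all $\eps\le1$.
\end{proposition}

\begin{proof}
Choose positive integers $n_1,n_2$ such that $\vartheta=n_1/(3n_1+2n_2)$ lies in $(\theta,(\gamma-2)/3)$. A cycle consists of $n_1$ applications of Proposition \ref{p:A} followed by $n_2$ applications of Proposition \ref{p:B}. It divides $\ell$ by $N^{D}$, $c$ by $N^{D_1}$ and $|\Omega_t|$ by at least $N^{D_2}$, where
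\[
D=\tfrac32n_1+(1+\alpha)n_2,\qquad D_1=(\tfrac12-2\alpha)n_1-2\alpha n_2,\qquad D_2=(1-3\alpha)n_2 .
\]
As $\alpha\to0$ we have $D_1/D\to\vartheta>\theta$ and $D_2/D\to1-3\vartheta>3-\gamma$. Fix $n$ so that $D_1\ge\theta D$ and $D_2\ge(3-\gamma)D$, and then fix $M$.

Let $\Phi_0\in C_c^\infty$ coincide on $B_1$ with a quadratic potential of velocity $(1,0,0)$ and stress $0$. Choose $c_0$ large, then $\ell_0$ small, and put $\tau_0=\ell_0/c_0$. In every frame, $\tilde v$ and $\tilde R$ are $O(1/c_0)$, and $|\nabla^K\tilde\Phi_0|\le C(c_0)\ell_0^{K-2}$. So $\Phi_0$ is $(\ell_0,\tau_0)$-regular. Also $0\notin\Omega_0$, because the active set avoids the interior of $B_1$.

Repeating the cycle, we obtain $(\ell_q,\tau_q)$-regular potentials $\Phi_q$ with decreasing envelopes $\Omega_q$. Here $q$ counts the single steps. The ratios $\ell_q/\ell_{q+1}$ are bounded, and
\[
c_q\lesssim\ell_q^\theta,\qquad|(\Omega_q)_t|\lesssim\ell_q^{3-\gamma},\qquad\|v_{q+1}-v_q\|_\infty\lesssim\ell_q^\theta,\qquad\|R_q\|_\infty\le c_q^2 .
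\]
Hence $v_q$ converges uniformly to some $V$, with $\|V-v_q\|_\infty\lesssim\ell_q^\theta$. By \eqref{ER}, the limit is a weak solution. It is nonzero since $V(0)=(1,0,0)$.

Lemma \ref{l:frames}(c) gives $|\nabla_xv_q|\lesssim1/\tau_q$ and $|(\partial_t+v_q\cdot\nabla_x)v_q|\lesssim c_q/\tau_q$. So $|\nabla v_q|\lesssim1/\tau_q$. For $|z-z'|\simeq\ell_q$ we get
\[
|V(z)-V(z')|\lesssim\ell_q^\theta+\ell_q/\tau_q\lesssim|z-z'|^\theta .
\]
Finally, let $\Sigma=\bigcap_q\Omega_q$. Outside $\Omega_q$ we have $V=v_q$, which is locally constant there. By \eqref{common}, $(\Sigma_t)_{\ell_q/2}\subset(\Omega_q)_t$. This gives the volume bound.
\end{proof}

\subsection*{Proof of Theorem \ref{t:main}}
We add up rescaled copies of one solution from Proposition \ref{p:block}, placed on disjoint sets. Let
\[
\beta_0=\frac{3-\gamma+2\theta}{1-\theta}<1,
\]
and fix $\beta_0<\beta<\beta'<1$. Take $V$ and $\Sigma$ from Proposition \ref{p:block} with parameters $\theta$ and $\gamma'\in(2+3\theta,\gamma)$. If $\gamma'$ is close to $2+3\theta$, then $\theta+(3-\gamma')/3$ is close to $1/3$. By \eqref{embed} and \eqref{energyreg} we may thus assume that $\psi:=e_V\in C^{\beta'}$. The rescaled field $\frac\ell\tau V(x/\ell,t/\tau)$ is again a solution, with energy $\ell^5\tau^{-2}\psi(t/\tau)$. After rescaling and translating, $\supp V\cup\Sigma\subset(0,1)^4$ and $\int\psi=1$.

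\emph{Step 1: decomposition of the energy profile.} For a positive integer $m$ and a function $f$ on $\R$, let
\[
\mathcal I_\tau f(t)=\frac1m\sum_{i\in\Z}f\Big(\frac{i\tau}m\Big)\psi\Big(\frac t\tau-\frac im\Big),\qquad\|f\|_{(\tau)}=\|f\|_\infty+\tau^\beta[f]_{C^\beta}.
\]
We claim that, with $C_0$ independent of $m$ and $\tau$,
\begin{equation}\label{riemann}
\|\mathcal I_\tau f-f\|_{(\tau)}\le C_0\big(\tau^\beta[f]_{C^\beta}+m^{\beta-\beta'}\|f\|_\infty\big).
\end{equation}
By scaling we may take $\tau=1$. The Riemann sum $\mathcal I_11$ is bounded in $C^{\beta'}$ and differs from $1$ by $O(m^{-\beta'})$. By interpolation, $\|\mathcal I_11-1\|_{(1)}\lesssim m^{\beta-\beta'}$. On any interval $[t_0,t_0+1]$, both $f-f(t_0)$ and $\mathcal I_1(f-f(t_0))$ have $C^\beta$ norm $\lesssim[f]_{C^\beta}$. This proves \eqref{riemann}.

Extend $e$ to a Lipschitz function on $\R$ with $E_0\le e\le BE_0$, where $E_0>0$ and $B\ge2$. Choose $\Lambda$, $\sigma$ and $m$, in this order, so that
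\[
\Lambda^{\beta_0}\ge4,\qquad2C_0\Lambda^{\beta_0-\beta}\le1,\qquad4C_0\sigma\le\Lambda^{-\beta_0},\qquad Bm^{\beta-\beta'}\le\sigma .
\]
Put $\tau_q=\tau_0\Lambda^{-q}$ and $E_q=E_0\Lambda^{-\beta_0q}$, and define
\[
g_0=e,\qquad f_q=g_q-E_{q+1},\qquad g_{q+1}=g_q-\mathcal I_{\tau_q}f_q .
\]
If $\tau_0$ is small, the bounds
\[
E_q/2\le g_q\le BE_q,\qquad\tau_q^\beta[g_q]_{C^\beta}\le\sigma E_q
\]
hold for $q=0$. If they hold for $q$, then $E_q/4\le f_q\le BE_q$, and \eqref{riemann} gives $\|g_{q+1}-E_{q+1}\|_{(\tau_q)}\le2C_0\sigma E_q$. By the choice of $\Lambda$ and $\sigma$, they then hold for $q+1$. Therefore $g_q\to0$ and
\begin{equation}\label{decomp}
e=\sum_{q\ge0}\mathcal I_{\tau_q}f_q .
\end{equation}

\emph{Step 2: placing the copies.} Let $\ell_q=c_0\tau_0\Lambda^{-q/(1-\theta)}$, with $c_0$ to be chosen. Then $\ell_q/\tau_q=c_0(\ell_q/\ell_0)^\theta$, and
\[
\phi_q:=BE_q\tau_q^2\ell_q^{-2}=BE_0c_0^{-2}(\ell_q/\ell_0)^{3-\gamma}.
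\]
Fix $c_0$ so large that $\sum_q\phi_q^{1/3}<1/8$. Then fix $\tau_0$ so small that Step 1 applies and $\phi_q\ge m\ell_q^3$ for all $q$. Let $k_q=\lceil\phi_q/(m\ell_q^3)\rceil$, and define $\ell_{q,i}$ by
\[
k_q\,\ell_{q,i}^5\,\tau_q^{-2}=\frac1mf_q\Big(\frac{i\tau_q}m\Big).
\]
Then $\ell_q\lesssim\ell_{q,i}\le\ell_q$. For each $(q,i)$ we take $k_q$ copies of $V$, with length $\ell_{q,i}$ and duration $\tau_q$, starting at time $i\tau_q/m$. The copies with indices $i$ and $i+m$ are disjoint in time. So generation $q$ needs only $mk_q$ disjoint spatial cubes of side $\ell_q$, and these fit in a cube of side $4\phi_q^{1/3}$. We line up these larger cubes along an axis of $\T^3$, so that they accumulate at a point $x_*$. All generations $j\ge q$ then lie within $C\phi_q^{1/3}$ of $x_*$.

Let $v$ be the sum of all the copies, restricted to $[0,T]$. The supports are disjoint, the amplitudes are $\lesssim\ell_q^\theta$, and the $C^\theta$ norms are uniformly bounded. Hence $v$ is a $C^\theta$ weak solution, and \eqref{decomp} gives (i). Let $S$ be the union of $\{x_*\}\times[0,T]$ and the copies of $\Sigma$, restricted to $[0,T]$. This set is closed and satisfies (ii). If $\ell_{q+1}<\eps\le\ell_q$, then
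\[
|(S_t)_\eps|\lesssim(\phi_q^{1/3}+\eps)^3+\sum_{j\le q}\phi_j\Big(\frac\eps{\ell_j}\Big)^{3-\gamma'}\lesssim\eps^{3-\gamma}\Big(1+\sum_{j\le q}\Big(\frac\eps{\ell_j}\Big)^{\gamma-\gamma'}\Big)\lesssim\eps^{3-\gamma}.
\]
This proves (iii). The Besov regularity follows from \eqref{embed}.\qed

\subsection*{Proof of Theorem \ref{t:besov}}
For (i) we follow the splitting in \cite{DH}, with a different choice of radius. Increasing $\kappa$ if necessary, assume $\kappa\ge1-h$. By \eqref{threshold} we can choose $\sigma$ with
\[
\frac{\kappa(1-3h)}{1-h}<\sigma<\min\{3\kappa,\ 3-\dimM(\{S_t\})\}.
\]
Then $|(S_t)_\eps|\lesssim\eps^\sigma$ for almost every $t$. For $|y|\le1$ put $\mu=(1-h)/\kappa\le1$ and $\eps=2|y|^\mu$. By H\"older's inequality,
\[
\int_{(S_t)_\eps}|v(x+y,t)-v(x,t)|^3\,dx\lesssim[v(t)]^3_{B^\theta_{3r,\infty}}|y|^{3\theta+\sigma\mu\frac{r-1}r}.
\]
Outside $(S_t)_\eps$, the increment is $\lesssim C(t)|y|\dist(x,S_t)^{-\kappa}$. Summing over dyadic values of the distance and using $\sigma<3\kappa$, we get
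\[
\int_{\T^3\setminus(S_t)_\eps}|v(x+y,t)-v(x,t)|^3\,dx\lesssim C(t)^3|y|^3\eps^{\sigma-3\kappa}\lesssim C(t)^3|y|^{3h+\sigma\mu}.
\]
Both exponents exceed $1$, because $\sigma\mu>1-3h$. So $v\in L^3_tB^s_{3,\infty}$ for some $s>1/3$, and the energy is constant.

For (ii), note that $\theta=h+(1-3h)/(3r)$, and that this expression is strictly increasing in $h$. We can therefore find $h'\in(h,1/3)$ and $\gamma'\in(2+3h',\min\{\gamma,3\})$ with $h'+(3-\gamma')/(3r)\ge\theta$. Apply Theorem \ref{t:main} with $h'$, $\gamma'$ and a strictly decreasing profile $e$.\qed

\section{Proof of Proposition \ref{p:A}}\label{s:A}

In this section
\[
\delta=\eta^{1/(2J)},\qquad\omega=\delta^J=N^{-\alpha/2},\qquad m=2Jn ,
\]
so that $\delta^m=1/N$. The first lemma removes the stress, up to $O(1/N)$, from a neighbourhood of one face of $P$. It uses that the normal to the face has nonzero components both in space and in time.

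\begin{lemma}\label{l:wall}
Let $\rho\in(0,1]$ and $k\ge2m+2$. Let $v$ be a smooth vector field and $R$ a smooth field of symmetric trace-free matrices on $B_{10}$, with
\[
|\nabla^jv|+|\nabla^jR|\lesssim\eta\rho^{-j}\qquad\text{for }0\le j\le k .
\]
For a potential $\Psi$ with $u=v[\Psi]$, put
\[
\mathcal E(\Psi)=R+\big(F[\Psi]-v\otimes u-u\otimes v-u\otimes u\big)^\circ .
\]
Let $\Pi$ be a face of $P$. Then there are a smooth potential $\Psi$ and a smooth symmetric trace-free field $Y$, supported in $B_{8.5}$ and within distance $6\delta\rho$ of $\supp R$, such that $\mathcal E(\Psi)=Y$ within distance $\delta\rho$ of $\Pi$, and
\[
|\nabla^j\Psi|\lesssim\eta(\delta\rho)^{2-j},\qquad|\nabla^jY|\lesssim N^{-1}\eta(\delta\rho)^{-j}\qquad\text{for }0\le j\le k-2m .
\]
\end{lemma}

\begin{proof}
Choose orthonormal coordinates $(s,y)$, with $s=\xi\cdot z-4$, in which $\Pi=\{s=0,\ |y|_\infty\le4\}$. Here $\xi$ is one of $\pm\xi_1,\dots,\pm\xi_4$. On $D=\{|s|\le3\delta\rho,\ |y|_\infty\le17/4\}\subset B_{8.5}$ we use the norms
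\[
[f]_j=\max_{a+|b|\le j}(\delta\rho)^a\rho^{|b|}\sup_D|\partial_s^a\partial_y^bf| .
\]
They satisfy $[fg]_j\lesssim[f]_j[g]_j$, and $[v]_k+[R]_k\lesssim\eta$.

Given a symmetric trace-free matrix $E$, define
\[
F_E=E-\frac{\xi_x\cdot E\xi_x}{|\xi_x|^2}\,\Id,\qquad u_E=-\frac{F_E\,\xi_x}{\xi_t},\qquad U_E=\begin{pmatrix}F_E&u_E\\ u_E^T&0\end{pmatrix}.
\]
Then $U_E\in V_\xi$ and $F_E^\circ=E$. For a field $E$ on $D$, let
\[
\mathcal SE(s,y)=\int_0^s(s-s')\,\mathcal P_\xi U_{E(s',y)}\,ds' .
\]
By \eqref{symbol}, the terms of $U[\mathcal SE]$ with two derivatives in $s$ add up to $U_E$. In each of the other terms, a derivative in $y$ costs $1/\rho$ and comes with an integration in $s$, which gains $\delta\rho$. Hence
\begin{equation}\label{param}
[\mathcal SE]_j\lesssim(\delta\rho)^2[E]_j,\qquad[U[\mathcal SE]-U_E]_{j-2}\lesssim\delta[E]_j .
\end{equation}
Define $\Psi_0=0$, $E_i=\mathcal E(\Psi_i)$ and $\Psi_{i+1}=\Psi_i-\mathcal SE_i$. Writing $v_i=v+v[\Psi_i]$ and $u_i=v[\mathcal SE_i]$, we have
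\[
E_{i+1}=E_i-F[\mathcal SE_i]^\circ+(v_i\otimes u_i+u_i\otimes v_i-u_i\otimes u_i)^\circ .
\]
Since $\eta\le\delta$, induction and \eqref{param} give, for $i\le m$,
\[
[E_i]_{k-2i}\lesssim\eta\delta^i,\qquad[v_i]_{k-2i}\lesssim\eta,\qquad[\Psi_i]_{k-2i}\lesssim\eta(\delta\rho)^2 .
\]
Take cutoffs $\chi_1,\chi_2$ supported in the interior of $D$, with $|\nabla^j\chi_i|\lesssim(\delta\rho)^{-j}$. We require that $\chi_2=1$ within distance $\delta\rho$ of $\Pi$, and that $\chi_1=1$ near $\supp\chi_2$. Then $\Psi=\chi_1\Psi_m$ and $Y=\chi_2E_m$ satisfy the identity and the estimates. Finally, if $R$ vanishes near a segment $D\cap\{y=y_0\}$, so do all $E_i$ and $\Psi_i$. This gives the claim about the supports.
\end{proof}

We turn to the proposition. Until Step 4, all frames are those of the original potential $\Phi$.

\emph{Step 1: separating the stress.} There are $25^4$ classes in Lemma \ref{l:frames}(b) and $P$ has $8$ faces, which makes $J$ pairs. We treat one pair at each of $J$ stages. After stage $k$ we will have a potential with velocity $v_k$ and stress $R_k+Y_k$. In every frame, on $B_{10}$, these will satisfy
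\begin{equation}\label{stage}
|Y_k|\lesssim N^{-1},\qquad|\nabla^jv_k|+|\nabla^jR_k|\lesssim\eta\delta^{-kj}\quad\text{for }j\le K-2-(2m+2)k .
\end{equation}
For $k=0$ this holds with $Y_0=0$, by Lemma \ref{l:frames}(c). At stage $k+1$, we apply Lemma \ref{l:wall} to $v_k$ and $R_k$, with $\rho=\delta^k$ and the given face, in the frame at each $z_i$ of the given class. The resulting potentials $\Psi$ have disjoint supports, and we add them all. In each of these frames we put $R_{k+1}=\mathcal E(\Psi)-Y$ and $Y_{k+1}=Y_k+Y$. Elsewhere nothing changes. Then \eqref{stage} holds for $k+1$.

The support of $R_{k+1}$ lies within $6\delta^{k+1}$ of that of $R_k$. A face treated at stage $k$ is at distance at least $\delta^k$ from $\supp R_k$. The later stages reduce this distance by $O(\delta^{k+1})$ in total. Let $\bar v=v_J$ and $\bar R=R_J$. We conclude that, in the frame at $z_i$, the field $\bar R$ vanishes within distance $\omega/4$ of $\partial O_i$. In the same way, $\supp R\subset\bigcup_i\A_{z_i}(B_3)$ implies $\supp\bar R\subset\bigcup_iP_i$. Thus $\supp\bar R\subset\bigcup_iO_i$. By the choice of $K$,
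\[
|\nabla^j\bar v|+|\nabla^j\bar R|\lesssim\eta\omega^{-j}\qquad\text{for }j\le n+3 .
\]

\emph{Step 2: oscillations.} Fix $i$ and work in the frame at $z_i$. Take $\zeta\in C_c^\infty(O_i)$ with $\zeta=1$ on $O_i\cap\supp\bar R$ and $|\nabla^j\zeta|\lesssim\omega^{-j}$. On $B_9$ solve
\[
\partial_tX+\bar v\cdot\nabla_xX=0,\qquad X(x,0)=x .
\]
The characteristics stay in $B_{10}$, since $|\bar v|\lesssim\eta$. As $\eta/\omega=\omega$ is small, differentiating the equation and using Gronwall's inequality gives $|\nabla^j(X-x)|\lesssim\eta\omega^{-j}$ for $j\le n+3$. In particular, the Jacobian matrix $H=\nabla_xX$ is close to $\Id$. For $y\in\T^3$ define
\[
w(z,y)=\zeta H^{-1}W\big(H(\Id+\bar R)H^T,y\big).
\]
Then $\langle w\rangle=0$ and $\langle w\otimes w\rangle=\zeta^2\,\Id+\bar R$ in $O_i$. Expand
\[
U(z,y):=(\bar v+w,1)^{\otimes2}-\big\langle(\bar v+w,1)^{\otimes2}\big\rangle=\sum_{k\in\Z^3\setminus\{0\}}U_k(z)e^{2\pi\mathrm ik\cdot y}.
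\]
The coefficients are supported in $\supp\zeta$. They satisfy $|\nabla^jU_k|\lesssim_a|k|^{-a}\omega^{-j}$ for $j\le n+2$ and every $a$.

Let $\xi(k)=\nabla(k\cdot X)$. The transport equation gives $(\bar v+w,1)\cdot\xi(k)=\zeta\,k\cdot W$. So $U_k\xi(k)$ is the $k$-th Fourier coefficient of $\zeta(k\cdot W)(\bar v+w,1)$. It vanishes because $W$ and $W\otimes W$ are divergence free. Thus the real and imaginary parts of $U_k$ lie in $V_{\xi(k)}$, and
\[
\Psi=-\frac1{(2\pi N)^2}\sum_{k\ne0}\mathcal P_{\xi(k)}U_k\,e^{2\pi\mathrm iNk\cdot X}
\]
is a real potential supported in $O_i$. By \eqref{symbol},
\begin{equation}\label{osc}
U[\Psi]=U(z,NX)+O\big((N\omega)^{-1}\big),\qquad|\nabla^j\Psi|\lesssim N^{j-2}\quad\text{for }j\le n+2 .
\end{equation}
We add these potentials for all $i$. In $O_i$, up to errors $O((N\omega)^{-1})$, the velocity becomes $\bar v+w(z,NX)$ and the stress becomes $\bar R+Y_J-\langle w\otimes w\rangle^\circ=Y_J$.

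Let $\hat v$ be equal to $\bar v+w(z,NX)$ in each $O_i$, and to $\bar v$ elsewhere. Then
\begin{equation}\label{vhat}
|\hat v|\lesssim1,\qquad|\nabla_x\hat v|\lesssim N,\qquad|(\partial_t+\hat v\cdot\nabla_x)\hat v|\lesssim\omega^{-1}.
\end{equation}
In the last bound, the term of order $N$ is $N\zeta^2H^{-1}(W\cdot\nabla_y)W$, which is zero.

\emph{Step 3: recovering the lost derivatives.} Each potential $\Psi$ added in Steps 1 and 2 satisfies $|\nabla^j\Psi|\lesssim N^{j-2}$ for $2\le j\le n+2$. In its own frame we replace it by $\varrho_s*\Psi$, with $s=N^{-1-\alpha}$. This changes $\nabla^2\Psi$ by $O((sN)^n)=O(1/N)$, and gives $|\nabla^K(\varrho_s*\Psi)|\lesssim s^{-K}$. Let $\Phi'$ be the sum of $\Phi$ and all the mollified potentials. Their supports have bounded overlap. So in every frame, on $B_{10}$,
\begin{equation}\label{outA}
|v'-\hat v|+|R'|\lesssim N^{-1+\alpha},\qquad|\nabla^K\Phi'|\lesssim N^{(1+\alpha)K}.
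\end{equation}

\emph{Step 4: the new frames.} Fix $z$ and work in the old frame at $z$. There $\ell'=N^{-3/2}$, $\tau'=N^{-1-2\alpha}$ and $c'=N^{-1/2+2\alpha}$. The frame of $\Phi'$ at $z$ becomes $L(x,t)=(\ell'x+\tau'tu,\tau't)$, where $u=v'(0)=O(1)$.

The function $f(t)=\hat v(tu,t)-u$ satisfies $f'=(\partial_t+\hat v\cdot\nabla_x)\hat v-f\cdot\nabla_x\hat v$. By \eqref{vhat} and \eqref{outA}, $|f'|\lesssim N^\alpha+N|f|$ and $|f(0)|\lesssim N^{-1+\alpha}$. Hence $|f|\lesssim N^{-1+\alpha}$ for $|t|\le10\tau'$. On $L(B_{10})$ we obtain
\[
\frac{|v'-u|}{c'}\lesssim\frac{N^{-1+\alpha}+N\ell'}{c'}\lesssim N^{-2\alpha},\qquad\frac{|R'|}{c'^2}\lesssim N^{-3\alpha}.
\]
Since $|L|\lesssim\tau'$ and $|L^{-1}|\le N^2$, the $K$-th derivatives of the potential in the new frame are
\[
\lesssim|L^{-1}|^4|L|^KN^{(1+\alpha)K}\lesssim N^{8-\alpha K}.
\]
For large $N$ all three quantities are at most $\eta$. So $\Phi'$ is $(\ell',\tau')$-regular.

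The perturbation and the new active set are contained in $\bigcup_i\A_{z_i}(B_9)$. The new frames have diameter $O(\tau')$ in the old ones, so $\Omega'\subset\bigcup_i\A_{z_i}(B_{9.5})$. Together with $\|v'-v\|_\infty\lesssim c$, this gives \eqref{common}.\qed

\section{Proof of Proposition \ref{p:B}}\label{s:B}

We first work with $C^{1,1}$ potentials and mollify only at the end. A potential $G$ is \emph{flat} on an open set if it is locally a polynomial of degree at most $2$ there and $R[G]=0$. Its velocity is then locally constant. The next lemma makes a potential flat in most of a cube.

\begin{lemma}\label{l:flat}
Let $Q$ be a grid cube of side $1$. Let $G\in C^{1,1}(\R^4;\W)$ satisfy $\|\nabla^2G\|_\infty\le\Gamma$, where $\Gamma\ge1$. There is $G'\in C^{1,1}(\R^4;\W)$, with $G'=G$ outside $Q$ and $\|\nabla^2G'\|_\infty\lessapprox\Gamma^4$, such that the grid cubes of side $1/M$ in $Q$ can be divided into good and bad ones as follows.
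\begin{enumerate}[label=(\alph*)]
\item The union $Z_b$ of the bad cubes satisfies $\cN(Z_b,1/M)\lessapprox M^2$.
\item In the interior of each good cube, $G'$ is flat outside $\lessapprox\Gamma$ hyperplanes. Their normals satisfy $|\xi_x|=1$ and $|\xi_t|\lessapprox\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a piecewise constant subsolution.} Let $\lambda=e^{\sqrt{\log M}}$ and $s_j=\lambda^{-j}$. Let $j_*\le\sqrt{\log M}$ be the largest integer with $s_{j_*}\ge1/M$. Then $\lambda\lessapprox1$, and $C^{j_*}\lessapprox1$ for any fixed $C$. Put $G_0=G$ and $G_{j+1}=G_j-\mathcal Q_{s_j}G_j$. By Lemma \ref{l:spline},
\[
\|\nabla^iG_{j+1}\|_\infty\le C^{j+1}\Gamma s_j^{2-i},\qquad i=0,1,2 .
\]
We have
\[
G=G_{j_*+1}+\sum_{j=0}^{j_*}\sum_{q\in s_j\mathbb L}b_{j,q},\qquad b_{j,q}(z)=G_j(q)\,b\Big(\frac{z-q}{s_j}\Big).
\]
For $1\le j\le j_*$ we get $\|\nabla^2b_{j,q}\|_\infty\lesssim C^j\lambda^2\Gamma\lessapprox\Gamma$. For fixed $j$, the supports of these terms have bounded overlap.

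Take $\chi\in C_c^\infty(\operatorname{int}Q)$, equal to $1$ at the points of $Q$ at distance at least $s_{j_*}$ from $\partial Q$, with $|\nabla^i\chi|\lesssim s_{j_*}^{-i}$. Define
\[
\hat G=G-\chi G_{j_*+1}-\sum_{j=1}^{j_*}\ \sum_{\supp b_{j,q}\subset Q}b_{j,q}.
\]
Then $\hat G=G$ outside $Q$, and $\|\nabla^2\hat G\|_\infty\lessapprox\Gamma$.

Where $\chi=1$, the function $\hat G$ is the sum of the terms $b_{j,q}$ that have not been subtracted. The ones that matter in $Q$ either have $j=0$ or have a support that meets $\partial Q$. By \eqref{plane} applied to the faces of $Q$, for each $j$ at most $Cs_j^{-2}$ of them meet a given time slab of width $2s_j$. Each is locally quadratic outside boundedly many pieces of hyperplanes. These pieces have diameter $\lesssim s_j$, and their normals belong to a fixed finite set with $\xi_x\neq0$. Let $Z$ be the union of these pieces and of $\{z\in Q:\dist(z,\partial Q)\le s_{j_*}\}$. By \eqref{plane},
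\begin{equation}\label{Zcount}
\cN(Z,1/M)\lesssim\sum_{j\le j_*}s_j^{-2}(s_jM)^2+s_{j_*}M^3\lessapprox M^2 .
\end{equation}
On each component of $Q\setminus Z$, the potential $\hat G$ is a quadratic polynomial.

\emph{Step 2: laminates.} Consider one such component. Its velocity $v$ and stress $R$ are constant, with $|v|\lessapprox\Gamma$ and $|R|\lessapprox\Gamma^2$. Let $\xi_x$ be a unit eigenvector of $R$ for its smallest eigenvalue $\mu$. Then
\[
R-\mu\,\Id=a_1\otimes a_1+a_2\otimes a_2\qquad\text{with }a_1,a_2\perp\xi_x .
\]
Let $w(s)$ be the $1$-periodic function which takes the four values $\pm\sqrt2a_1$, $\pm\sqrt2a_2$ on consecutive intervals of length $1/4$. It satisfies $\langle w\rangle=0$ and $\langle w\otimes w\rangle^\circ=R$. With $\xi=(\xi_x,-v\cdot\xi_x)$, the matrix
\[
U(s)=(v+w(s),1)^{\otimes2}-\big\langle(v+w,1)^{\otimes2}\big\rangle
\]
belongs to $V_\xi$ and has mean zero. Let $\Theta$ be the periodic, mean-zero solution of $\Theta''=\mathcal P_\xi U$. By \eqref{symbol}, adding $M^{-2}\Theta(M\xi\cdot z)$ to $\hat G$ produces the velocity $v+w(M\xi\cdot z)$ and the stress $R-\langle w\otimes w\rangle^\circ=0$.

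Take a cutoff $\zeta$, supported in $Q\setminus Z$ and equal to $1$ at the points of $Q$ at distance at least $1/M$ from $Z$, with $|\nabla^i\zeta|\lesssim M^i$. Define
\[
G'=\hat G+\zeta M^{-2}\Theta(M\xi\cdot z),
\]
with $\Theta$ and $\xi$ depending on the component. Since $|U|\lessapprox\Gamma^2$ and $|\xi|\lessapprox\Gamma$, we have $\|\nabla^2G'\|_\infty\lessapprox\Gamma^4$. Call a cube good if its distance from $Z$ is at least $1/M$. Then (a) follows from \eqref{Zcount}, and (b) holds with the hyperplanes $4M\xi\cdot z\in\Z$.
\end{proof}

We now prove the proposition. In the first two steps we fix $i$, work in the frame of $\Phi$ at $z_i$, and write $O$ for the set $O_i$ of \eqref{cells}. Its boundary lies in boundedly many faces of the sets $P_j$. By Lemma \ref{l:frames}(a) and \eqref{plane},
\[
\cN(\partial O\cup\partial P,s)\lesssim s^{-2}\qquad\text{for }s\le1 .
\]
Let $G$ be the potential of Lemma \ref{l:frames}(c), multiplied by a cutoff which equals $1$ on $B_9$.

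\emph{Step 1: $n$ generations of cubes.} We define potentials $G^k$ and families $\mathcal D_k$ of grid cubes of side $M^{-k}$, for $k=0,\dots,n$. Let $G^0=G$, and let $\mathcal D_0$ consist of the unit cubes that meet $O$. Let $Q\in\mathcal D_k$.

If $Q\subset O$, we apply Lemma \ref{l:flat} to $G^k$ in $Q$ and put the bad subcubes in $\mathcal D_{k+1}$. For this we use the rescaling $G\mapsto M^{2k}G(M^{-k}\,\cdot)$, which preserves second derivatives. If $Q\not\subset O$, then $Q$ meets $\partial O$. In this case we leave the potential unchanged in $Q$, and put all the subcubes that meet $O$ in $\mathcal D_{k+1}$. This defines $G^{k+1}$. Good cubes are never modified again.

Since $n$ is fixed, $\|\nabla^2G^k\|_\infty\lessapprox1$ for all $k\le n$. Let $d_k$ be the largest number of cubes of $\mathcal D_k$ that meet a time slab of width $2M^{-k}$. Then $d_0\lesssim1$ and
\[
d_{k+1}\lessapprox M^2d_k+M^3\cN(\partial O,M^{-k})\lesssim M^2d_k+M^{2k+3}.
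\]
Hence $d_k\lessapprox M^{2k+1}$. At most $CM^3d_k$ good cubes of side $M^{-k-1}$ meet a time slab of width $2M^{-k-1}$.

Let $Z_i$ be the union of $\partial O$, $\partial P$, the cubes of $\mathcal D_n$, the boundaries of all good cubes, and the pieces of hyperplanes in the good cubes given by Lemma \ref{l:flat}(b). Then $G^n$ is flat in $O\setminus Z_i$. By \eqref{plane} and $N=M^n$,
\begin{equation}\label{count}
\cN(Z_i,1/N)\lessapprox N^2+d_n+\sum_{k<n}M^3d_k\,(NM^{-k-1})^2\lessapprox M^2N^2 .
\end{equation}

\emph{Step 2: mollification.} Take $\chi\in C_c^\infty(O)$, equal to $1$ at the points of $O$ at distance at least $1/N$ from $\partial O$, with $|\nabla^j\chi|\lesssim N^j$. Put
\[
\Psi_i=\chi\,(\varrho_{1/N}*G^n-G).
\]
The function $G^n-G$ is $C^{1,1}$ and vanishes outside $O$. So it is $\lessapprox N^{-2}$ within distance $2/N$ of $\partial O$. Also $|\nabla^j(\varrho_{1/N}*G-G)|\lesssim N^{j-2}$ for $j\le K$. Within distance $1/N$ of $\partial O$ we therefore have $|\nabla^j(\varrho_{1/N}*G^n-G)|\lessapprox N^{j-2}$ for $0\le j\le K$. In the rest of $O$ we have $\chi=1$, and the same bound holds for $2\le j\le K$. Thus
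\begin{equation}\label{outB}
|\nabla^2\Psi_i|\lessapprox1,\qquad|\nabla^K\Psi_i|\lessapprox N^{K-2}.
\end{equation}
Near any point of $O$ at distance greater than $2/N$ from $Z_i$, the potential $G+\Psi_i$ has the same second derivatives as $G^n$. So it is flat there.

\emph{Step 3: conclusion.} Let $\Phi'$ be the sum of $\Phi$ and all the $\Psi_i$, which have disjoint supports. By \eqref{outB}, in every old frame we have $|v'|+|R'|\lessapprox1$ and $|\nabla^K\Phi'|\lesssim N^K$ on $B_{10}$. In the old frame at $z$, the new scales are $\ell'=N^{-1-\alpha}$, $\tau'=N^{-1-3\alpha}$ and $c'=N^{2\alpha}$. The new frame at $z$ is then a linear map $L$ with $|L|\lesssim N^{-1-\alpha}$ and $|L^{-1}|\le N^2$. In the new frame we get
\[
|\tilde v'|\lessapprox N^{-2\alpha},\qquad|\tilde R'|\lessapprox N^{-4\alpha},\qquad|\nabla^K\tilde\Phi'|\lesssim N^{8-\alpha K}.
\]
So $\Phi'$ is $(\ell',\tau')$-regular for large $N$.

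The part of $A$ outside the sets $O_i$ lies in $\bigcup_i\partial P_i$. Together with Step 2 and Lemma \ref{l:frames}(c), this shows that $A'\subset\bigcup_i\A_{z_i}((Z_i)_{2/N})$. Therefore
\[
\Omega'\subset\bigcup_i\A_{z_i}\big((Z_i)_{3/N}\big)\subset\bigcup_i\A_{z_i}(B_9),
\]
and \eqref{common} follows.

Finally, let $I(t)$ be the number of sets $\A_{z_i}(B_9)$ that meet the time $t$. For each of them, the slice of $\A_{z_i}(B_{10})$ at time $t$ has volume $\gtrsim\ell^3$. These slices lie in $\Omega_t$ and have bounded overlap, so $I(t)\ell^3\lesssim|\Omega_t|$. By \eqref{count},
\[
|\Omega'_t|\lessapprox I(t)\,\ell^3N^{-3}M^2N^2\lesssim N^{-1+2\alpha}|\Omega_t| .
\]
For large $N$ this gives $|\Omega'_t|\le N^{-1+3\alpha}|\Omega_t|$.\qed

\end{document}
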